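# Unconditional dimension and density theorems for arboreal Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational map of degree $d\ge2$ over a number field, not postcritically finite, and let $t$ be an eventually stable base point. We prove that the degree of the field generated by $f^{-n}(t)$ grows doubly exponentially in $n$. Under mild further conditions, the arboreal Galois group has Hausdorff dimension $1$, and the primes modulo which a given orbit meets $t$ have density $0$. For general base points, such conclusions were previously known only under the $abc$ or Vojta conjectures. We verify all our hypotheses for $100\%$ of monic integer polynomials of each degree.

## 1. Introduction

Let $K$ be a number field, let $f\in K(x)$ have degree $d\ge2$, and let $t\in\mathbb P^1(K)$. Write $f^n$ for the $n$-th iterate and $K_n=K(f^{-n}(t))$. A point is *wandering* if its forward orbit is infinite. It is *postcritical* if it equals $f^j(c)$ with $c$ critical and $j\ge1$. The map is *postcritically finite* (PCF) if no critical point is wandering.

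If $t$ is not postcritical, its iterated preimages form a $d$-ary tree. Then $\operatorname{Gal}(K_n/K)$ embeds in the automorphism group $W_n$ of the first $n$ levels, which has order $d!^{(d^n-1)/(d-1)}$. The Hausdorff dimension of $G=\varprojlim\operatorname{Gal}(K_n/K)$ is
$$\dim G=\liminf_{n\to\infty}\frac{\log[K_n:K]}{\log|W_n|}.$$
For $a\in\mathbb P^1(K)$, let $\mathcal P(a,t)$ be the set of primes $\mathfrak p$ such that $f^n(a)\equiv t\pmod{\mathfrak p}$ for some $n$ with $f^n(a)\ne t$.

Two questions have driven the subject since Odoni [Od]. How large is $G$? Does $\mathcal P(a,t)$ have density zero?

### Previous results

* **Special pairs.** Stoll [St], Looper [Lo], Kadets [Ka], Benedetto–Juul [BJ] and Specter [Sp] constructed pairs with $\operatorname{Gal}(K_n/K)=W_n$ for all $n$. These constructions use special relations, for example that $t$ is critical or preperiodic.
* **Conditional results.** For general $t$, finite index theorems are known in degrees $2$ and $3$. They assume (eventual) stability together with the $abc$ or Vojta conjectures [GNT, BT, JK+].
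* **Unconditional size.** For non-PCF maps, $[K_n:K]$ is conjectured to grow doubly exponentially. Pagano [Pa] proved the singly exponential bound $e^{cn}$ for non-PCF unicritical polynomials. Leung and Petsche [LP] conjecture that dimension zero occurs only for power, Chebyshev and Lattès maps when $t$ is non-exceptional. Ji, Song and Xie [JSX] recently classified the virtually abelian cases.
* **Density.** Odoni [Od] showed that for each $\varepsilon>0$, almost all monic integer polynomials give upper density below $\varepsilon$. Jones [J08] proved density zero for four families of quadratics, and predicted it for nearly all non-PCF monic quadratics; see also [HJM]. The recent fixed-point theorems of [FR, Ra] concern a transcendental base point.

### New results

Following Jones and Levy [JL], call $(f,t)$ *eventually stable* if the divisor $(f^n)^*(t)$ is a sum of a bounded number of closed points over $K$. For a polynomial, this means that $f^n(x)-t$ has a bounded number of irreducible factors.

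We also use a condition of Juul [Ju].

> $(*)$ There is a critical point $c$ of local degree $2$ such that $f^j(c)\ne f^i(c')$ whenever $c'$ is critical, $1\le i\le j$ and $(c',i)\neq(c,j)$.

It implies that $c$ is wandering. For a quadratic polynomial, $(*)$ just says that $f$ is not PCF.

**Theorem A.** *Suppose that $f$ is not PCF and $(f,t)$ is eventually stable. Then there is $\delta>0$ such that $[K_n:K]\ge\exp(\delta d^n)$ for all large $n$.*

**Theorem B.** *Suppose that $f$ satisfies $(*)$, that $(f,t)$ is eventually stable, and that $t$ is not postcritical. Assume also:*

1. *$t$ is wandering, or $f$ is a quadratic polynomial;*
2. *for all large $n$ and all $\alpha\in f^{-n}(t)$, the Galois action on $f^{-1}(\alpha)$ over $K(\alpha)$ is primitive. (This is automatic if $d$ is prime.)*

*Then $\dim G=1$. More precisely, for large $n$ the index $[W_n:\operatorname{Gal}(K_n/K)]$ is a fixed integer times $2^{b_n}$, where $b_n$ is an integer and $b_n=o(d^n)$.*

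**Theorem C.** *Suppose that $f$ satisfies $(*)$ and $(f,t)$ is eventually stable. Then $\mathcal P(a,t)$ has natural density zero for every $a\in\mathbb P^1(K)$. So does the set of primes modulo which $t$ is periodic.*

In particular, Jones's prediction holds for every eventually stable non-PCF quadratic polynomial over every number field.

The next two statements supply the stability hypothesis in large classes of examples.

**Theorem D.** *Fix $d\ge2$, and take $K=\mathbb Q$ and $t=0$. Among monic $f\in\mathbb Z[x]$ of degree $d$ with coefficients in $[-H,H]$, the proportion with all of the following properties tends to $1$ as $H\to\infty$:*

* *every iterate of $f$ is irreducible;*
* *$\dim G=1$;*
* *for every $a\in\mathbb Z$, the primes dividing some nonzero $f^n(a)$ have density zero.*

This replaces Odoni's $\varepsilon$ by $0$. For $d=2$, irreducibility of all iterates for almost all $f$ was known; see [ALOS].

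**Corollary E.**

1. *Let $f=x^2+c$ be non-PCF with $c\in\mathcal O_K$, and let $t\in K$ be non-periodic. Then every $\mathcal P(a,t)$ has density zero. If $t$ is not postcritical, then $[K_n:K]=2^{(1-o(1))2^n}$.*
2. *If moreover $K=\mathbb Q$, $t\in\mathbb Z$ and all $f^n(x)-t$ are irreducible, then $[K_n:\mathbb Q]=2^{2^n-O(2^{n/2})}$.*
3. *For every non-PCF polynomial $f\in K[x]$ there is a finite set of primes $S$ such that the conclusion of Theorem A holds for every $t\in K$ that is not $S$-integral. If $f$ satisfies $(*)$, so does the conclusion of Theorem C. If in addition $d$ is prime, so does that of Theorem B.*

### Limits of the results

We do not prove that $G$ has finite index, and we do not prove eventual stability in general. Jones and Levy conjectured eventual stability for all non-periodic $t$. The counterexamples of Tucker and Zhu [TZ] are power maps, which are PCF. Because we use Faltings' theorem, the constants are ineffective.

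Some extra hypotheses are needed. For $f=x+1/x$ and the preperiodic point $t=0$, the dimension is $1/2$ [JM]. The map $x^3+5$ permutes $\mathbb F_p$ whenever $p\equiv2\pmod3$, so "not PCF" cannot replace $(*)$ in Theorem C.

### Method

The usual approach needs a *new* ramified prime at each level, and this is where $abc$ enters. Faltings' theorem gives only a *large* ramified prime, which may have occurred before. We show that this suffices.

Inertia at a large prime acts on one prescribed subtree and on a bounded number of much smaller subtrees. Commutators remove the unwanted pieces. An induction with no loss of depth then produces elements supported on any single subtree. To separate different subtrees, and to prove Theorem D, we use primes modulo which the base point is periodic.

Applying Siegel's or Faltings' theorem to critical orbits is a known device [J08, BI+]. The inertia calculation is a form of Beckmann's specialization theorem [Be], used for arboreal groups by König [Kö]. Lemma 2.1 is the standard double commutator trick from the theory of branch groups [Gr].

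## 2. Trees and commutators

For a non-postcritical $\alpha\in\mathbb P^1(\overline K)$, let $T_\alpha$ be the tree whose vertices of depth $n$ are the points of $f^{-n}(\alpha)$. Preimages lie *below* their images, and a vertex counts as its own ancestor. Let $G_\alpha$ be the image of $\operatorname{Gal}(\overline K/K(\alpha))$ in $\operatorname{Aut}T_\alpha$, so that $G=G_t$. For $w\in T_\alpha$, the stabilizer of $w$ in $G_\alpha$ induces exactly $G_w$ on $T_w$.

Write $H|_k$ for the restriction of a group $H$ to depths at most $k$. A *leaf transposition* in $W_k$ exchanges two siblings of depth $k$ and fixes all other vertices.

Call $\alpha$ *stable* if it is not postcritical and $G_\alpha$ is transitive on every level. Preimages of stable points are stable. The phrase *for all deep $\alpha$* means for all $\alpha\in f^{-n}(t)$ with $n$ sufficiently large.

The number of closed points in $(f^n)^*(t)$, counted with multiplicity, is nondecreasing in $n$. Hence $(f,t)$ is eventually stable exactly when all deep $\alpha$ are stable. In that case $t$ is not periodic. Eventual stability persists over any finite extension $L/K$, since a closed point splits into at most $[L:K]$ closed points.

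An automorphism is *supported on* a set $Z$ of vertices if every vertex it moves lies strictly below a member of $Z$. Let $R_H(w)$ be the subgroup of $H$ supported on $w$, viewed as a group of automorphisms of $T_w$. Put $R_\alpha(w)=R_{G_\alpha}(w)$. This is a normal subgroup of $G_w$.

A group of automorphisms of $T_w$ is *$r$-active* if it moves a vertex of depth $r$ in $T_w$. An $r$-active normal subgroup of a level-transitive group moves every vertex of depth at least $r$. We write $[x,y]=xyx^{-1}y^{-1}$, and $H'$ for the commutator subgroup.

**Lemma 2.1.** *If $g$ moves $w$ and $x,y$ are supported on $w$, then $[x,g]$ agrees with $x$ on $T_w$, and $[[x,g],y]=[x,y]$. Consequently, for any group $H$ of tree automorphisms:*

1. *A normal subgroup of $H$ that moves $w$ contains $R_H(w)'$.*
2. *If $R_H(w)$ is $r$-active, and so is $R_H(u)$ for all $u$ at distance $r$ below $w$, then $R_H(w)'$ is $2r$-active.*

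*Proof.* We have $[x,g]=x\cdot gx^{-1}g^{-1}$. The second factor is supported on $g(w)\neq w$, so it commutes with $x$ and $y$. This gives the first sentence and (1). For (2), take $g\in R_H(w)$ moving some such $u$, and consider $[x,g]$ with $x\in R_H(u)$. ∎

Applying (1) to the normal subgroup $R_\beta(\alpha)$ of $G_\alpha$ gives the following.

**Lemma 2.2.** *Let $\alpha\in T_\beta$ be stable and let $R_\beta(\alpha)$ be $r$-active. Then $R_\beta(w)\supseteq R_\alpha(w)'$ for every $w$ of depth at least $r$ in $T_\alpha$.*

## 3. Ramification deep in the tree

Let $v$ be a nonarchimedean valuation of $\overline K$, and denote reduction by a bar. For points $x,y$ with $v$-primitive homogeneous coordinates, put
$$\langle x,y\rangle_v=v(x_0y_1-x_1y_0).$$
This is nonnegative, and it is positive exactly when $\bar x=\bar y$. If $f$ has good reduction, Gauss's lemma shows that fibres of $f^n$ reduce to fibres of $\bar f^n$ with multiplicities, and that
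$$\langle f^n(x),y\rangle_v=\sum_{u\in f^{-n}(y)}\langle x,u\rangle_v,\tag{3.1}$$
where $u$ is counted with multiplicity.

Call $v$ *good* if $f$ has good reduction and the critical points of $\bar f$ are the reductions of those of $f$. Throughout this section, $S$ denotes a finite set of rational primes. All valuations outside a suitable $S$ are good. Likewise, any given finite set of points has distinct reductions outside a suitable $S$.

**Lemma 3.1.** *Let $t$ be non-postcritical, let $x\in\mathbb P^1(K)$ be wandering, and fix $e\ge2$ and $S$. For all large $n$ there is a prime $\mathfrak p$ of $K$ outside $S$ with $\langle f^n(x),t\rangle_{\mathfrak p}\notin e\mathbb Z$. Here the valuation is normalized on $K$.*

*Proof.* Put $L=K_3$. Choose six of the $d^3\ge8$ distinct points of $f^{-3}(t)$, and a rational function $\varphi$ over $L$ with divisor $\beta_1+\beta_2+\beta_3-\beta_4-\beta_5-\beta_6$. Enlarge $S$ so that outside $S$ all valuations are good, the points of $f^{-3}(t)$ have distinct reductions, and $v(\varphi(y))=\sum\pm\langle y,\beta_i\rangle_v$ for all $y$.

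Suppose the assertion fails for some $n\ge3$ with $f^n(x)\ne t$, and put $y=f^{n-3}(x)$. At each prime of $L$ outside $S$, the sum
$$\sum_{\beta\in f^{-3}(t)}\langle y,\beta\rangle=\langle f^n(x),t\rangle$$
is divisible by $e$ and has at most one nonzero term. So all valuations of $\varphi(y)$ outside $S$ are divisible by $e$.

By finiteness of the class group and the unit theorem, $\varphi(y)=uz^e$ with $z\in L$ and $u$ in a fixed finite subset of $L^\times$. Each curve $uz^e=\varphi(y)$ is a degree $e$ cover of the line, totally ramified at six points and unramified elsewhere. Its genus is $2e-2\ge2$, so by Faltings' theorem [Fa] it has finitely many $L$-points. As $x$ is wandering, only finitely many $n$ can occur. ∎

**Lemma 3.2.** *Let $(f,t)$ be eventually stable, let $x\in\mathbb P^1(K)$ be wandering, and fix $e\geq 2$ and $S$. For all deep $\alpha$ there is a valuation $v$ outside $S$ with $v(K(\alpha)^\times)=\mathbb Z$ and $\langle x,\alpha\rangle_v\notin e\mathbb Z$.*

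*Proof.* Choose $m$ such that all $\beta\in f^{-m}(t)$ are stable. Replacing $(K,t)$ by each $(K(\beta),\beta)$ in turn, we may assume that $t$ is stable. If $\alpha\in f^{-n}(t)$, then $f^{-n}(t)$ is the set of conjugates of $\alpha$. So (3.1) becomes
$$\langle f^n(x),t\rangle_{\mathfrak p}=\sum_{\mathfrak P\mid\mathfrak p}[\mathbb F_{\mathfrak P}:\mathbb F_{\mathfrak p}]\,\langle x,\alpha\rangle_{\mathfrak P},$$
where $\mathfrak P$ runs over primes of $K(\alpha)$ with their normalized valuations. Now apply Lemma 3.1. ∎

Given a good $v$, call a non-root vertex of $T_\alpha$ *singular* if its reduction is a critical point of $\bar f$. Put $B=4d$. The next lemma controls inertia on the whole infinite tree.

**Lemma 3.3.** *Let $v$ be good, with inertia group $I\subset\operatorname{Gal}(\overline K/K(\alpha))$.*

1. *If two distinct vertices of $T_\alpha$ of equal depth have the same reduction, then each has a singular ancestor. In particular, every vertex moved by $I$ has a singular ancestor.*
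2. *Suppose $\bar\alpha$ is not periodic of period at most $k$. Then there is a set $Z$ of at most $B$ vertices of depth $k$ such that every vertex moved by $I$ either has a singular ancestor of depth at most $k$, or lies strictly below a member of $Z$.*

*Proof.* (1) Apply $f$ to both vertices until they become distinct siblings. These siblings have the same reduction, which is therefore a multiple point of a fibre of $\bar f$. The second assertion follows because $I$ preserves reductions.

(2) Let $Z$ consist of the vertices of depth $k$ that have no singular ancestor but have a singular descendant. By (1), it remains only to bound $|Z|$, and the members of $Z$ have distinct reductions. Each reduction lies in $\bar f^{-k}(\bar\alpha)$ and in one of the at most $2d-2$ critical orbits of $\bar f$.

A forward orbit contains at most two points of $\bar f^{-k}(\bar\alpha)$. Indeed, suppose distinct such points $y_1,y_2,y_3$ occur at times $i_1<i_2<i_3$. Then $\bar f^{\,i_2-i_1}(\bar\alpha)=\bar\alpha$, so $i_2-i_1>k$. Hence $y_2$ and $y_3$ lie on the cycle of $\bar\alpha$. But $\bar f^k$ is injective on that cycle, a contradiction. ∎

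**Proposition 3.4.** *Let $f$ be non-PCF and $(f,t)$ eventually stable.*

1. *There is $s\ge1$ with the following property. Fix $j\ge0$, $k\ge j+s$ and $S$. For all deep $\alpha$ and every $w$ of depth $j$ in $T_\alpha$, some $\gamma\in G_\alpha$ moves a vertex at distance $s$ below $w$, and is supported on $w$ together with at most $B$ vertices of depth $k$. It can be taken from the inertia group of a valuation outside $S$.*
2. *If $(*)$ holds and $j\ge1$ is fixed, then $G_\alpha|_j$ contains a leaf transposition for all deep $\alpha$.*

*Proof.* Extending $K$ only shrinks the groups, so we may assume that all critical points are $K$-rational.

(1) Take a wandering critical point $c$. Choose $s\geq1$ so large that $b=f^s(c)$ has the following property: if the orbit of a critical point $c'$ meets that of $c$, then $b=f^{i'}(c')$ for some $i'\ge1$. Such a $c'$ is wandering. Hence for every critical $c'$,
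$$f^i(c')=f^j(b)\quad\Longrightarrow\quad i>j\ \text{ and }\ f^{i-j}(c')=b.\tag{3.2}$$

Let $e\ge2$ be the local degree of $f^s$ at $c$, and put $x=f^j(b)$. Enlarge $S$ so that valuations outside $S$ are good, and so that reduction is injective on
$$f^{-s}(b)\ \cup\ \{f^i(c'):c'\text{ critical},\ 0\le i\le s+j+k\}.$$
For deep $\alpha$, take $v$ from Lemma 3.2. Then $\bar\alpha=\bar x$, and this point is not periodic of period at most $k$.

If a singular vertex of depth $i\le k$ reduces to $\bar c'$, then $f^i(c')=x$. By (3.2), we have $i>j$, and the ancestor of depth $j$ reduces to $\bar b$. By Lemma 3.3(1), the vertices of depth $j$ therefore have distinct reductions. Exactly one of them, $w$, reduces to $\bar b$, and all singular vertices of depth at most $k$ lie strictly below $w$. Lemma 3.3(2) now gives the required support for every element of $I$.

Choose $y\in f^{-s}(w)$ with $\bar y=\bar c$. Two applications of (3.1) give
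$$\langle x,\alpha\rangle_v=\langle b,w\rangle_v=e\,\langle y,c\rangle_v.\tag{3.3}$$
Thus $\langle y,c\rangle_v\notin\mathbb Z$. So $K(y)/K(\alpha)$ is ramified at $v$, and some $\gamma\in I$ moves $y$. Since $\alpha$ is stable, conjugation replaces $w$ by any other vertex of depth $j$.

(2) Take $c$ from $(*)$, and apply Lemma 3.2 with $x=f^j(c)$ and $e=2$. Choose $S$ so that $v$ is good and reduction is injective on $f^{-1}(f(c))\cup\{f^i(c'):c'\text{ critical},\ 0\le i\le j\}$.

By $(*)$, every singular vertex of depth at most $j$ has depth exactly $j$ and reduces to $\bar c$. As before, a unique vertex of depth $j-1$ reduces to $\overline{f(c)}$. Exactly two of its children reduce to $\bar c$, and $I$ fixes all other vertices of depth at most $j$. The computation (3.3), with $b=f(c)$, shows that $I$ moves these two. ∎

## 4. Elements supported on one subtree

**Theorem 4.1.** *Let $f$ be non-PCF and $(f,t)$ eventually stable. There is $C$ such that, for all deep $\beta$, the group $R_\beta(w)$ is $C$-active for every $w\in T_\beta$.*

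*Proof.* Let $s$ be as in Proposition 3.4, and put $r=2s$.

**Step 1.** *Fix $j$. For all deep $\alpha$, the group $R_\alpha(w)$ is $r$-active for every $w$ of depth $j$ in $T_\alpha$.*

Put $k=j+s(B^2+1)$. Take $\alpha$ stable and so deep that Proposition 3.4(1) applies, with this $k$, at each of the depths $j,j+s,\dots,k-s$.

Choose $\gamma_1$ supported on $\{w\}\cup Z_1$ and moving a vertex $w'$ at distance $s$ below $w$. Choose $\gamma_2$ supported on $\{w'\}\cup Z_2$ and moving a vertex at distance $s$ below $w'$. Here each $Z_i$ consists of at most $B$ vertices of depth $k$. We may assume $Z_1\cap T_w=\emptyset$.

Let $H$ be the stabilizer of $w'$ in $G_\alpha$. We claim that each $z\in Z_1$ has an $H$-orbit of size greater than $B^2$.

For $i\in\{j,j+s,\dots,k-s\}$, let $u$ be the ancestor of $z$ of depth $i$. Take the element attached to $u$ by Proposition 3.4(1). After conjugating it by the stabilizer of $u$, we may assume that it moves the ancestor of $z$ of depth $i+s$. It fixes $u$. It also fixes $w'$, because $T_u$ is disjoint from $T_w$ and $w'$ has depth at most $k$. The path to the image of $z$ first differs from the path to $z$ at a depth in $(i,i+s]$. So these $B^2+1$ images of $z$ are distinct, which proves the claim.

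A Haar-random $h\in H$ therefore satisfies $hZ_2\cap Z_1\neq\emptyset$ with probability less than $1$. Replacing $\gamma_2$ by a suitable $h\gamma_2h^{-1}$, we may assume that $Z_1\cap Z_2=\emptyset$.

Both elements preserve $T_w$, and outside $T_w$ they now move disjoint sets of vertices. Thus $[\gamma_2,\gamma_1]\in R_\alpha(w)$. Apply Lemma 2.1 to the tree truncated at depth $k$. It shows that this commutator agrees with $\gamma_2$ on $T_{w'}$ down to depth $k$. So the commutator moves a vertex at distance $2s$ below $w$.

**Step 2.** Take $\beta$ so deep that every $\alpha\in T_\beta$ is stable and satisfies Step 1 for $j=2r$ and $j=3r$. By Lemma 2.1(2), the group $R_\alpha(w)'$ is $2r$-active whenever $w$ is at distance $2r$ below $\alpha$. For such a pair, Lemma 2.2 gives
$$R_\beta(\alpha)\text{ is $2r$-active}\quad\Longrightarrow\quad R_\beta(w)\text{ is $2r$-active}.$$
The group $R_\beta(\beta)=G_\beta$ is $2r$-active. By induction, so is $R_\beta(w)$ whenever the depth of $w$ is a multiple of $2r$. Every vertex has such a descendant within distance $2r$, so $C=4r$ works. ∎

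**Proof of Theorem A.** Fix $\beta\in f^{-m}(t)$ as in Theorem 4.1. As $w$ runs over the vertices of depth $n-C$ in $T_\beta$, the images of the groups $R_\beta(w)$ in $G_\beta|_n$ are nontrivial and have disjoint supports. Hence
$$[K_{m+n}:K]\ \ge\ \#\bigl(G_\beta|_n\bigr)\ \ge\ 2^{d^{\,n-C}}.\qquad∎$$

The same proof works if just one iterated preimage of $t$ is stable.

## 5. Full dimension

Theorem 4.1 leaves open the possibility that the Galois actions on two different subtrees determine one another. We exclude this with a prime modulo which one root is periodic and the other is not.

**Lemma 5.1.** *Let $E$ be a finite extension of $\mathbb Q_p$ over which $f$ has good reduction. Let $\alpha_0\in\mathbb P^1(E)$ be non-periodic, with $\bar f^\ell(\bar\alpha_0)=\bar\alpha_0$ for some $\ell\geq1$. Let $e$ be the local degree of $\bar f^\ell$ at $\bar\alpha_0$.*

*There is a constant $A$ with the following property. For every sequence with $f^\ell(\alpha_{i+1})=\alpha_i$ and $\bar\alpha_i=\bar\alpha_0$, the extension $E(\alpha_i)/E$ has ramification index at least $e^i/A$ and residue degree at most $A$.*

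*Proof.* Normalize $v(E^\times)=\mathbb Z$ and move $\bar\alpha_0$ to $0$. On the residue disc of $0$, the map $f^\ell$ is a power series $F\in\mathcal O_E[[x]]$ of Weierstrass degree $e$. By Weierstrass preparation, $[E(\alpha_i):E]\le e^i$. So it suffices to bound the ramification index, and we may assume $e\ge2$.

By Hensel's lemma, $F$ has an $E$-rational fixed point in the disc. Move it to $0$. Then $\alpha_0\ne0$, and $v(F(x))\ge\min\{1+v(x),\,e\,v(x)\}$ on the disc. Hence
$$0<v(\alpha_{i+1})\le\max\{v(\alpha_i)-1,\ v(\alpha_i)/e\}.$$
After a bounded number of steps $v(\alpha_i)\le1$, and from then on each step divides the valuation by at least $e$. Thus $0<v(\alpha_i)\le Ae^{-i}$. The ramification index is at least $1/v(\alpha_i)$. ∎

**Proposition 5.2.** *Let $f$ be non-PCF, $(f,t)$ eventually stable and $t$ non-postcritical. Suppose that $t$ is wandering or $f$ is a quadratic polynomial. Then $R_t(w)$ is $2C$-active for all deep $w$.*

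*Proof.* Fix $m\geq1$ such that every $\alpha\in f^{-m}(t)$ is stable and satisfies Theorem 4.1. It suffices to show that $R_t(\alpha)\ne1$ for each such $\alpha$. Indeed, Lemma 2.2 then gives $R_t(w)\supseteq R_\alpha(w)'$ for all deep $w\in T_\alpha$, and $R_\alpha(w)'$ is $2C$-active by Lemma 2.1(2).

Fix $\alpha$. We first note:

> $(\dagger)$ For every $M\ge m$, some $\gamma\in G$ is nontrivial on $T_\alpha$ and is supported on at most $B$ vertices of depth $M$ in $T_t$.

To see this, choose $S$ so that valuations outside $S$ are good, and $\bar t$ differs from the reductions of $f^i(t)$ and $f^i(c')$ for all $1\le i\le M$ and all critical $c'$. Proposition 3.4(1), applied at a deep descendant of $\alpha$, gives an inertia element outside $S$ that is nontrivial on $T_\alpha$. The tree $T_t$ has no singular vertex of depth at most $M$. So Lemma 3.3(2), applied at the root $t$, gives $(\dagger)$.

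**Case 1: $f$ is a quadratic polynomial and $t$ is preperiodic.** Since $t$ is not periodic, we can enlarge $S$ so that $\bar t$ is not periodic. Then $\bar f^{-m}(\bar t)$ does not contain $\infty$, and it meets the orbit of the finite critical point at most once. For $M=m$, the set $Z$ in the proof of Lemma 3.3 therefore has at most one element. Hence $1\ne\gamma\in R_t(\alpha)$.

**Case 2: $t$ is wandering.** We claim:

> $(\ddagger)$ There is $M>m$ such that, for every $w\in T_\alpha$, each orbit of $\operatorname{Stab}_G(w)$ on $f^{-M}(t)\setminus T_\alpha$ has more than $4B^2$ elements.

Apply Lemma 3.1 over $K(\alpha)$ with both points equal to $\alpha$. We obtain a good $v$ such that $\bar\alpha$ is periodic and the points of $f^{-m}(t)$ have distinct reductions. Since $\bar f^m$ is injective on periodic points, no other point of $f^{-m}(t)$ has periodic reduction.

Let $E$ be the completion of $K(\alpha)$ at $v$, with residue field $\mathbb F_q$. By Lemma 5.1, every level of $T_\alpha$ contains a vertex $w$ such that $E(w)/E$ has residue degree at most $A$. As $\alpha$ is stable, it suffices to prove $(\ddagger)$ for these vertices.

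Let $z\in f^{-M}(t)\setminus T_\alpha$. The points $\bar z,\bar f(\bar z),\dots,\bar f^{M-m}(\bar z)$ are distinct, because the last one is not periodic. They all lie in $\mathbb P^1(\mathbb F_q(\bar z))$, so $[\mathbb F_q(\bar z):\mathbb F_q]\ge\log_q(M-m)$. Hence $z$ has at least $\log_q(M-m)/A$ conjugates over $E(w)$. Taking $M$ large proves $(\ddagger)$.

For this $M$, take $\gamma$ from $(\dagger)$, supported on $Z_1\subset f^{-M}(t)$ with $|Z_1|\le B$. Let $w\in T_\alpha$ be a vertex moved by $\gamma$. By Lemma 2.1(2), the group $R_\alpha(w)$ is nonabelian. Lift two of its noncommuting elements to $x,y\in\operatorname{Stab}_G(\alpha)$, and put
$$\eta=[[x,\gamma],y].$$
By Lemma 2.1, the restriction of $\eta$ to $T_\alpha$ is nontrivial and supported on $w$. Also, $\eta$ is a product of four conjugates of $\gamma^{\pm1}$. So it is supported on a set $Z_2\subset f^{-M}(t)$ with $|Z_2|\le4B$.

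By $(\ddagger)$ and the averaging argument used in Theorem 4.1, we can conjugate $\eta$ by an element of $\operatorname{Stab}_G(w)$ so that $Z_1\cap Z_2\subset T_\alpha$. Then $[\eta,\gamma]$ is trivial outside $T_\alpha$. By Lemma 2.1 it is nontrivial on $T_w$. Thus $R_t(\alpha)\ne1$. ∎

**Proof of Theorem B.** A primitive permutation group containing a transposition is the full symmetric group. So Proposition 3.4(2) gives $G_\alpha|_1=S_d$ for all deep $\alpha$.

Fix $k$. For all deep $\alpha$ and each $1\le j\le k$, the group $G_\alpha|_j$ contains a leaf transposition. Conjugating it by the stabilizer of the parent, and then using transitivity, gives all leaf transpositions. By induction on $j$,
$$G_\alpha|_k=W_k\quad\text{for all deep }\alpha.\tag{5.1}$$

Take $k=2C+h$ with $h\ge1$. By Proposition 5.2, for deep $\alpha$ the group $R_t(\alpha)|_k$ is a $2C$-active normal subgroup of $W_k$. By Lemma 2.1(1), it contains the copy of $W_h'$ below each vertex of depth $2C$. All leaf transpositions of $W_h$ are conjugate, so $W_h'$ contains the product of any two of them.

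Now view $\operatorname{Gal}(K_n/K_{n-1})$ inside $\ker(W_n\to W_{n-1})=S_d^{\,d^{n-1}}$, and let $i_n$ be its index. Apply the previous paragraph to all $\alpha\in f^{-(n-k)}(t)$. For large $n$, the group $\operatorname{Gal}(K_n/K_{n-1})$ then contains every element of the kernel that is even on the leaves below each vertex of depth $n-h$. Therefore
$$i_n\ \text{ divides }\ 2^{d^{\,n-h}}.\tag{5.2}$$
Since $h$ is arbitrary and $[W_n:\operatorname{Gal}(K_n/K)]=i_1i_2\cdots i_n$, the theorem follows. ∎

## 6. Prime divisors of orbits

**Lemma 6.1.** *Let $\Gamma\le W_{C+2}$ be level-transitive, and suppose that both $\Gamma|_{C+1}$ and $\Gamma$ contain leaf transpositions. Let $N$ be a $C$-active normal subgroup of $\Gamma$. Then every coset of $N$ in $\Gamma$ contains an element with no fixed leaf.*

*Proof.* First work in $\Gamma|_{C+1}$. Choose $g$ in the given coset with as few fixed vertices of depth $C+1$ as possible. We claim that $g$ fixes no $N$-orbit at that depth pointwise.

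Suppose $g$ fixes the orbit of $z$ pointwise. By transitivity, $\Gamma|_{C+1}$ contains a leaf transposition $\tau=(z\ z')$. Choose $\nu\in N$ moving the parent of $z$. Then
$$[\tau,\nu]=(z\ z')(\nu z\ \nu z')\in N|_{C+1}.$$
Since $g$ fixes $z$ and $\nu z$, the element $g[\tau,\nu]$ moves all four of these vertices. It agrees with $g$ elsewhere. This contradicts minimality and proves the claim.

Now, among elements of the coset with this restriction to depth $C+1$, choose $g$ with as few fixed leaves as possible. Suppose $g$ fixes a leaf $z$ with parent $u$. By the claim, there is $\nu\in N$ such that $g$ moves $\nu u$. Take a leaf transposition $\tau=(z\ z')\in\Gamma$. Then $g[\tau,\nu]$ moves $z$ and $z'$. It also moves $\nu z$ and $\nu z'$, because it moves their parent. It agrees with $g$ elsewhere, again contradicting minimality. ∎

**Proof of Theorem C.** By Theorem 4.1 and Proposition 3.4(2), we can choose $m$ so that Lemma 6.1 applies to
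$$\Gamma=G_w|_{C+2},\qquad N=R_\alpha(w)|_{C+2}$$
for all $\alpha\in f^{-m}(t)$ and all $w\in T_\alpha$.

Fix such an $\alpha$. Let $X_n$ be the number of vertices of depth $n$ fixed by a Haar-random element of $G_\alpha$. The probabilities $p_n(\alpha)=\Pr(X_n>0)$ decrease to a limit $p$. We show that $p=0$.

Transitivity gives $\mathbb E X_n=1$, so $\Pr(X_n>A)\le1/A$ for every positive integer $A$. Condition on a coset of $\prod_wR_\alpha(w)$, where $w$ runs over the vertices of depth $n$. On this coset, the set of fixed vertices of depth $n$ is constant. The actions below these fixed vertices are independent, and each is uniform on a coset of $R_\alpha(w)$ in $G_w$. By Lemma 6.1, each has probability at least $\theta=1/|W_{C+2}|$ of fixing no vertex at distance $C+2$ below $w$. Hence
$$p_n(\alpha)-p_{n+C+2}(\alpha)\ \ge\ \theta^A\Pr(1\le X_n\le A)\ \ge\ \theta^A\bigl(p_n(\alpha)-1/A\bigr).$$
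Letting $n\to\infty$ gives $p\le1/A$. As $A$ is arbitrary, $p=0$.

We finish with Odoni's argument. Fix $n>m$. For all but finitely many primes $\mathfrak p$ in either set of the theorem, $\bar t$ lies in $\bar f^n(\mathbb P^1(\mathbb F_{\mathfrak p}))$. After discarding finitely many more primes, $\mathfrak p$ is unramified in $K_n$ and the distinct points of $f^{-n}(t)$ have distinct reductions. Frobenius at $\mathfrak p$ then fixes a point of $f^{-n}(t)$, and hence also its image $\alpha\in f^{-m}(t)$.

By Chebotarev's theorem, such primes have upper density at most $\sum_{\alpha\in f^{-m}(t)}p_{n-m}(\alpha)$. This tends to $0$ as $n\to\infty$. ∎

## 7. Almost all polynomials

Let $f\in\mathbb Z[x]$ be monic of degree $d$, and let $\lambda$ be a partition of $d$. Call a prime $p$ a *$\lambda$-prime for $f$* if:

* $\bar f\in\mathbb F_p[x]$ is squarefree and $\bar f(0)=0$;
* $\bar f$ has a root $\beta\in\mathbb F_p$ such that $\bar f(x)-\beta$ is squarefree with factorization type $\lambda$.

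Because $0$ is fixed modulo $p$, a single such prime gives information at every level.

**Lemma 7.1.** *Suppose that $f$ is irreducible and has a $\lambda$-prime for every $\lambda$. Then for all $n\ge1$, the polynomial $f^n$ is irreducible, and $f(x)-\alpha$ has Galois group $S_d$ over $\mathbb Q(\alpha)$ for every root $\alpha$ of $f^n$.*

*Proof.* Suppose that $f^n$ is irreducible, with root $\alpha$. Let $p$ be a $\lambda$-prime, with associated root $\beta$. Then $\bar f^n(\beta)=0$ and
$$(\bar f^n)'(\beta)=\bar f'(\beta)\,\bar f'(0)^{n-1}\ne0.$$
By Hensel's lemma there is an embedding $\mathbb Q(\alpha)\to\mathbb Q_p$ with $\alpha\equiv\beta$. So the Galois group of $f(x)-\alpha$ over $\mathbb Q(\alpha)$ contains a Frobenius element of cycle type $\lambda$.

A subgroup of a finite group that meets every conjugacy class is the whole group. So this Galois group is $S_d$. In particular $f^{n+1}$ is irreducible, and the induction continues. ∎

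**Lemma 7.2.** *For each $\lambda$, almost all $f$ have a $\lambda$-prime.*

*Proof.* Consider monic $P\in\mathbb F_p[y]$ of degree $d$ with $P(0)=P(1)=0$ that are squarefree and have $d-1$ distinct finite critical values. The last two conditions amount to the nonvanishing of a fixed integer polynomial in the coefficients. This polynomial is not identically zero, since two roots of a general complex polynomial can be moved to $0$ and $1$. So there are $(1+o(1))p^{d-2}$ such $P$.

For $p>d$, the polynomial $P(y)-u$ has Galois group $S_d$ over $\overline{\mathbb F}_p(u)$. Indeed, the cover is tame, so its group is transitive and generated by the finite inertia groups, which are generated by transpositions.

The splitting field is unramified at $u=0$, while the extension defined by $u=\beta^{1-d}$ is totally ramified there. Hence $P(y)-\beta^{1-d}$ has group $S_d$ over $\overline{\mathbb F}_p(\beta)$, and so also over $\mathbb F_p(\beta)$.

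The genus of this cover is bounded in terms of $d$. By Chebotarev's theorem for function fields [FJ, §6.4], the number of $\beta\in\mathbb F_p^\times$ for which $P(y)-\beta^{1-d}$ is squarefree of type $\lambda$ is $c_\lambda p+O_d(\sqrt p)$. Here $c_\lambda>0$ is the proportion of elements of type $\lambda$ in $S_d$.

For each such pair $(P,\beta)$, put $\bar f(x)=\beta^dP(x/\beta)$. This polynomial is monic and squarefree, it vanishes at $0$ and $\beta$, and
$$\bar f(x)-\beta=\beta^d\bigl(P(x/\beta)-\beta^{1-d}\bigr).$$
Each $\bar f$ arises from at most $d-1$ pairs. So there is $\kappa>0$ such that every large $p$ is a $\lambda$-prime for a proportion at least $\kappa/p$ of the $p^d$ residue classes of $f$. The lemma follows from the Chinese remainder theorem and the divergence of $\sum1/p$. ∎

**Lemma 7.3.** *For almost all $f$, the point $0$ is wandering and $(*)$ holds.*

*Proof.* Write $f=x^d+a_{d-1}x^{d-1}+\dots+a_0$ with $|a_i|\le H$, and fix $\varepsilon>0$. Discarding a proportion $O(\varepsilon)$ of the polynomials, assume that $|a_0|$, $|a_{d-1}|$ and $|a_0+a_{d-1}|$ are at least $\varepsilon H$. Let $H$ be large. Implied constants below depend on $d$ and $\varepsilon$.

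For $|z|\ge4H$ we have $\frac12|z|^d\le|f(z)|\le2|z|^d$. Moreover
$$f^2(0)=a_0^{d-1}(a_0+a_{d-1})+O(H^{d-1}),$$
so $|f^2(0)|\gg H^d$. Thus $0$ is wandering.

By Rouché's theorem, $f'$ has $d-2$ roots of size $O(1)$. Their critical values are $O(H)$. The remaining root is $c=-\frac{d-1}{d}a_{d-1}+O(1)$. It is simple, and
$$|f(c)|=\bigl|c^{d-1}(c+a_{d-1})\bigr|+O(H^{d-1})\gg H^d.$$

Let $M_1=O(H)$ be the maximum of $4H$ and the absolute values of the other finite critical values. Put $M_{n+1}=2M_n^d$. By induction and the maximum principle, $|f^i(c')|\le M_n$ for $1\le i\le n$ and every finite critical point $c'\ne c$. Also by induction, $|f^n(c)|\ge4M_n$, and $|f^n(c)|$ is strictly increasing for $n\geq1$. This gives $(*)$. Finally let $\varepsilon\to0$. ∎

**Proof of Theorem D.** It is classical that almost all $f$ are irreducible. By Lemmas 7.1–7.3, almost all $f$ have every iterate irreducible and satisfy all the hypotheses of Theorems B and C with $t=0$. ∎

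## 8. Proof of Corollary E

**(1)** Eventual stability here is a theorem of Jones and Levy [JL]. It also follows from Lemma 5.1, as we now show.

At a prime above $2$, the map $\bar f$ is purely inseparable and permutes the points over the residue field. So $\bar t$ is periodic, say of period $\ell$. The local degree is $e=2^\ell$, and every point of $f^{-\ell i}(t)$ reduces to $\bar t$. Each such point therefore has degree at least $2^{\ell i}/A$ over $K$. This bounds the number of irreducible factors. Now apply Theorems B and C.

**(2)** We make (5.1) quantitative by Runge's method. Let $\alpha\in f^{-m}(t)$ with $m\ge1$. By [Ka, Corollary 2.6] (see also [St]), we have $G_\alpha|_k=W_k$ if the discriminants of $f^j(x)-\alpha$, for $1\le j\le k$, are independent modulo squares in $\mathbb Q(\alpha)$.

Modulo squares, these discriminants are $\pm(f^j(0)-\alpha)$. Their norms to $\mathbb Q$ are $f^j(x_0)-t$, where $x_0=f^m(0)$. So it suffices to show that $P(x_0)$ is not a square, for every
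$$P(x)=\prod_{j\in J}\bigl(f^j(x)-t\bigr),\qquad\emptyset\ne J\subseteq\{1,\dots,k\}.$$

The polynomial $P\in\mathbb Z[x]$ is monic and squarefree, of even degree $D<2^{k+1}$. Its roots are bounded by some $\rho\ge1$ depending only on $c$ and $t$. Expand
$$\sqrt{P(x)}=x^{D/2}\sum_{i\ge0}u_ix^{-i}.$$
The binomial series gives $4^iu_i\in\mathbb Z$, and Cauchy's estimate gives $|u_i|\le2^D(2\rho)^i$.

Let $Q$ be the polynomial part of this expansion, and put $R=P-Q^2$. Then $Q$ is monic, and $R$ is nonzero of degree less than $D/2$. Both $2^DQ$ and $4^DR$ have integer coefficients of size $e^{O(D)}$. So there is $A=A(c,t)$ such that
$$0<|R(x_0)|<2^{-D}|Q(x_0)|\qquad\text{whenever }|x_0|>A^D.$$
If $P(x_0)=y^2$ with $y\ge0$, then $y-|Q(x_0)|$ is a nonzero element of $2^{-D}\mathbb Z$. This forces $|R(x_0)|\ge2^{-D}|Q(x_0)|$, a contradiction.

Since $\log|f^m(0)|\gg2^m$ for large $m$, we conclude that $G_\alpha|_k=W_k$ for all $k\le m-O(1)$. In the proof of (5.2) we may therefore take $h=n/2-O(1)$. This gives $\log_2i_n=O(2^{n/2})$, and summing over $n$ proves (2).

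**(3)** Choose $S$ so that, outside $S$, the coefficients and finite critical points of $f$ are integral and the leading coefficient is a unit. Suppose $v(t)<0$ at a prime outside $S$, with $v$ normalized on $K$. Then $t$ is wandering and not postcritical. Every $\alpha\in f^{-n}(t)$ has $v(\alpha)=v(t)/d^n$, so $[K(\alpha):K]\ge d^n/|v(t)|$. Hence $(f,t)$ is eventually stable, and Theorems A, B and C apply as stated. ∎
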